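# Period and index in Shafarevich-Tate groups

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $X$ be an everywhere locally trivial torsor of period $n$ under an abelian variety over a number field. Cassels proved that $X$ has index $n$ if it is a curve. In higher dimension the known bounds for the index grow exponentially with the dimension. Put
$$N(n)=\begin{cases}n^2 & \text{if } n \text{ is odd,}\\ 2n^2 & \text{if } n \text{ is even.}\end{cases}$$
We show that in every dimension $X$ carries an explicit family of local $0$-cycles of degree $N(n)$ orthogonal to its whole Brauer group. We also show that $N(n)$ is best possible, by constructing locally trivial torsors of period $n$ and index exactly $N(n)$. For instance, an element of order $2$ in a Shafarevich-Tate group can have index $8$. These results are unconditional. Granting the local-global conjecture for $0$-cycles, they imply that over every number field the largest index of a locally trivial torsor of period $n$ is $N(n)$.

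## Contents

1. Introduction
2. Notation
3. A correspondence that makes Brauer classes constant
4. A crystallographic group
5. The invariant of an unramified character
6. Torsors of large index
7. Consequences of the conjecture on $0$-cycles

## 1. Introduction

A torsor $X$ under an abelian variety $A$ over a field $k$ has two basic numerical invariants. Its *period* is its order in $H^1(k,A)$, and its *index* is the greatest common divisor of the degrees of its closed points. Lang and Tate [LT] showed that the period $n$ divides the index, and that the index divides $n^{2g}$, where $g=\dim A$. Over a number field the two can differ already for $g=1$ [Ca2]. But Cassels [Ca1] proved that they agree on the Shafarevich-Tate group of an elliptic curve.

The period-index problem for $\text{Ш}(A)$ asks what replaces Cassels' theorem when $g>1$. Clark [Cl] showed that if $A$ is strongly principally polarized, then an element of $\text{Ш}(A)[n]$ splits over an extension of degree at most $g!\,n^g$. Since his bound and that of Lang and Tate both grow with $g$, one might expect the index of a locally trivial torsor of fixed period to be unbounded.

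There is a conjectural formula for the index of any smooth projective variety over a number field. Let $\operatorname{ind}_{\mathrm{BM}}(X)$ be the least $d\geq1$ for which there are local $0$-cycles of degree $d$, one at each place, that together are orthogonal to $\operatorname{Br}(X)$. This number divides the index, and the conjecture of Colliot-Thélène, Sansuc, Kato and Saito predicts equality. For rational points on torsors, Creutz [Cr] proved that the locally constant Brauer classes account for the whole Brauer-Manin obstruction. For $0$-cycles of higher degree the rest of the Brauer group has to be taken into account.

Our main result determines how large $\operatorname{ind}_{\mathrm{BM}}(X)$ can be. Let $N(n)=\gcd(n,2)\,n^2$.

* Every locally trivial torsor $X$ of period $n$, of any dimension and over any number field, satisfies $\operatorname{ind}_{\mathrm{BM}}(X)\mid N(n)$ (Corollary 3).
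* For every $n$ there is a locally trivial torsor $X$ of period $n$ over a number field with $\operatorname{ind}(X)=\operatorname{ind}_{\mathrm{BM}}(X)=N(n)$ (Theorem 9).

No polarization is involved, and $\text{Ш}$ is not assumed finite. The second statement shows that for even $n$ the index on $\text{Ш}$ need not divide the square of the period. Together with the conjecture, the two statements solve the period-index problem for $\text{Ш}$ (Theorem 11). We should be clear about what is missing: the upper bound is proved for $\operatorname{ind}_{\mathrm{BM}}$, and for the index itself it is conditional.

The factor $2$ appears in the upper bound because $x(x-1)/2$ is integer-valued, and in the examples because the Klein bottle has no cohomology in degree $3$. Antieau and Williams [AW] met the same function $N(n)$ in a different problem, that of the index of topological Brauer classes on complexes of dimension $6$.

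Section 3 proves the upper bound. It uses the endomorphisms of $X$ given by integers congruent to $1$ modulo $n$. Such maps are a familiar tool in this subject; compare [Cr] and [CV]. The point here is to let them act on cocycles, which gives the exact constant. Sections 4 and 5 prepare the group theory and the class field theory for the examples. The invariant in Section 5 is Kim's arithmetic Chern-Simons invariant [Ki], [C+], and its expression as an Artin symbol is due to Bleher, Chinburg, Greenberg, Kakde, Pappas and Taylor [B+]. The examples are built in Section 6, and the conditional consequences are collected in Section 7.

## 2. Notation

Fix an integer $n\geq2$, and write
$$\varepsilon=\gcd(n,2),\qquad N=N(n)=\varepsilon n^2 .$$
(For $n=1$ all our results are trivial.)

If $k$ is a field of characteristic $0$, then $\overline k$ is an algebraic closure and $G_k=\operatorname{Gal}(\overline k/k)$. If $k$ is a number field, then $\mathcal O_k$ is its ring of integers and $k_v$ is its completion at a place $v$. Fundamental groups are étale fundamental groups. Cochains on profinite groups are continuous. Cohomology of schemes is flat cohomology, which agrees with étale cohomology for smooth coefficients.

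Let $X$ be a smooth projective geometrically integral variety over a number field $k$. Given $\beta\in\operatorname{Br}(X)$ and a $0$-cycle $z_v=\sum m_x[x]$ on $X_{k_v}$, put
$$\langle\beta,z_v\rangle=\sum_x m_x\operatorname{inv}_{k_v(x)}\beta(x)\in\mathbf Q/\mathbf Z .$$
A family $(z_v)$ indexed by all the places has *degree $d$* if every $z_v$ does. It is *unobstructed* if $\sum_v\langle\beta,z_v\rangle=0$ for all $\beta\in\operatorname{Br}(X)$. The degrees of unobstructed families form a subgroup of $\mathbf Z$, whose positive generator is $\operatorname{ind}_{\mathrm{BM}}(X)$. By the reciprocity law, a global $0$-cycle gives an unobstructed family. Hence
$$\operatorname{ind}_{\mathrm{BM}}(X)\mid\operatorname{ind}(X).\tag{1}$$

## 3. A correspondence that makes Brauer classes constant

Let $A$ be an abelian variety of dimension $g$ over a field $k$ of characteristic $0$, and let $X$ be a torsor under $A$ whose period divides $n$. Choose a cocycle $\xi$ with values in $A[n]$ that represents $X$. We may then identify $X(\overline k)$ with $A(\overline k)$, with $\sigma\in G_k$ acting by $x\mapsto\sigma x+\xi_\sigma$. Since $n\xi_\sigma=0$, multiplication by $n$ defines a finite étale $k$-morphism $q:X\to A$, and multiplication by $1+jn$ defines a $k$-morphism
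$$\phi_j:X\longrightarrow X\qquad(j=0,1,2).$$

Define
$$a_0=\frac{\varepsilon(n+1)(2n+1)}2,\qquad a_1=-\varepsilon(2n+1),\qquad a_2=\frac{\varepsilon(n+1)}2 .$$
These are integers. Lagrange interpolation at $1$, $1+n$ and $1+2n$ gives
$$\sum_{j=0}^2a_j\,Q(1+jn)=N\cdot Q(0)\tag{2}$$
for every polynomial $Q$ of degree at most $2$ over a $\mathbf Q$-algebra. In particular $a_0+a_1+a_2=N$.

### 3.1. *Quadratic cocycles*

Let $T\cong\widehat{\mathbf Z}^{2g}$ be the full Tate module of $A$, so that $\pi_1(A,0)=T\rtimes G_k$. Let $\pi$ be the fundamental group of $X$ based at the geometric point $0$. The map $q$ identifies $\pi$ with an open subgroup of $T\rtimes G_k$ that surjects onto $G_k$ and meets $T$ in $nT$. Thus for each $\sigma\in G_k$ the set
$$T_\sigma=\{t\in T:(t,\sigma)\in\pi\}$$
is a coset of $nT$. The morphism $\phi_j$ fixes the base point, and $q\circ\phi_j=[1+jn]\circ q$. So $\phi_j$ acts on $\pi$ by
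$$(t,\sigma)\longmapsto((1+jn)t,\sigma).\tag{3}$$

Let $B$ be a finite abelian group. Call a function $\widehat{\mathbf Z}^r\to B$ *quadratic* if it is a linear combination, with coefficients in $B$, of the $\widehat{\mathbf Z}$-valued functions
$$1,\qquad x_i,\qquad x_ix_j,\qquad \binom{x_i}2 .$$
This property is preserved by affine substitutions with coefficients in $\widehat{\mathbf Z}$. It therefore makes sense for functions on $T_\sigma\times T_\tau$, using coordinates given by a base point and a basis of $nT\times nT$.

LEMMA 1. *Let $B$ be a finite $G_k$-module. Every class in $H^2(\pi,B)$ is represented by a cocycle $f$ such that, for all $\sigma,\tau\in G_k$, the function*
$$(t,t')\longmapsto f\big((t,\sigma),(t',\tau)\big)$$
*is quadratic on $T_\sigma\times T_\tau$.*

*Proof.* Represent the class by an extension of profinite groups
$$1\longrightarrow B\longrightarrow\tilde\pi\longrightarrow\pi\longrightarrow1 ,$$
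and let $H\subset\tilde\pi$ be the preimage of $nT$. Since $nT$ acts trivially on $B$, the group $H$ is a central extension of $nT$ by $B$. Choose $h_1,\dots,h_{2g}\in H$ lifting a basis of $nT$. For $x\in nT$ with coordinates $x_i$, put
$$s(x)=h_1^{x_1}\cdots h_{2g}^{x_{2g}} .$$

For $y,z\in H$ and $a,b\in\widehat{\mathbf Z}$ we have
$$(yz)^a=y^az^a[z,y]^{\binom a2},\qquad y^az^b=z^by^a[y,z]^{ab}.$$
These are the usual identities in a group with central commutators when $a,b\in\mathbf Z$, and they extend by continuity. Consider a product $y_1^{\ell_1}\cdots y_r^{\ell_r}$, where the $y_i\in H$ are fixed and the $\ell_i$ are affine functions of some variables in $\widehat{\mathbf Z}$. Write each $y_i$ as a value of $s$ times an element of $B$. Expand the powers by the first identity, and reorder the factors by the second. This puts the product in the form $b\cdot s(z)$, where $z$ is its image in $nT$ and $b\in B$ is a quadratic function of the variables.

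Now choose a continuous set-theoretic section $\sigma\mapsto g_\sigma$ of $\tilde\pi\to G_k$, and let $\bar g_\sigma$ be the image of $g_\sigma$ in $\pi$. Then $x\bar g_\sigma\mapsto s(x)g_\sigma$ is a continuous section of $\tilde\pi\to\pi$. Let $f$ be its cocycle. We have
$$s(x)g_\sigma\cdot s(x')g_\tau=\Big(\prod_i h_i^{x_i}\cdot\prod_i(g_\sigma h_ig_\sigma^{-1})^{x_i'}\cdot(g_\sigma g_\tau g_{\sigma\tau}^{-1})\Big)\,g_{\sigma\tau}.$$
For fixed $\sigma$ and $\tau$, the expression in parentheses is a product of the kind just considered. Its $B$-component is $f(x\bar g_\sigma,x'\bar g_\tau)$, which is therefore quadratic in $(x,x')$. □

### 3.2. *The upper bound*

THEOREM 2. *For every $\beta\in\operatorname{Br}(X)$, the class*
$$a_0\,\phi_0^*\beta+a_1\,\phi_1^*\beta+a_2\,\phi_2^*\beta$$
*lies in the image of $\operatorname{Br}(k)$.*

*Proof.* The group $\operatorname{Br}(X)$ is torsion, so $\beta$ comes from $H^2(X,\mu_m)$ for some $m$. This group equals $H^2(\pi,\mu_m)$, because an abelian variety in characteristic $0$ is a $K(\pi,1)$. Choose a cocycle $f$ as in Lemma 1, and write $\mu_m$ additively.

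Fix $\sigma$ and $\tau$. Then
$$f\big((t,\sigma),(t',\tau)\big)=\sum_\nu Q_\nu(t,t')\,b_\nu$$
is a finite sum with $b_\nu\in\mu_m$. Here each $Q_\nu$ is a polynomial function on $T\times T$ of total degree at most $2$, with coefficients in $\widehat{\mathbf Z}\otimes\mathbf Q$, taking values in $\widehat{\mathbf Z}$ on $T_\sigma\times T_\tau$. Apply (2) to the polynomial $r\mapsto Q_\nu(rt,rt')$. This gives
$$\sum_ja_j\,Q_\nu\big((1+jn)t,(1+jn)t'\big)=N\cdot Q_\nu(0,0).$$
For $(t,t')\in T_\sigma\times T_\tau$, each term on the left lies in $\widehat{\mathbf Z}$, and the right side does not depend on $(t,t')$. By (3), the cocycle $\sum_ja_j\phi_j^*f$ depends only on $(\sigma,\tau)$. It is thus inflated from $G_k$. □

COROLLARY 3. *Let $X$ be a torsor of period dividing $n$ under an abelian variety over a number field. If $X$ has a $0$-cycle of degree $d$ over every completion, then $\operatorname{ind}_{\mathrm{BM}}(X)$ divides $d\cdot N(n)$. In particular, if $X$ is locally trivial, then*
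$$\operatorname{ind}_{\mathrm{BM}}(X)\mid N(n).$$

*Proof.* Let $(z_v)$ be a family of degree $d$, and put $z_v'=\sum_ja_j(\phi_j)_*z_v$. The family $(z_v')$ has degree $dN$. Given $\beta\in\operatorname{Br}(X)$, choose $\gamma\in\operatorname{Br}(k)$ mapping to $\sum_ja_j\phi_j^*\beta$. Then
$$\sum_v\langle\beta,z_v'\rangle=\sum_v\langle\gamma,z_v\rangle=d\sum_v\operatorname{inv}_v\gamma=0.\qquad\square$$

*Remark.* For $n=2$ the construction says that for any points $x_v\in X(k_v)$, the $0$-cycles
$$15\,[x_v]-10\,[3x_v]+3\,[5x_v]$$
form an unobstructed family of degree $8$.

## 4. A crystallographic group

Let $M=\mathbf Z^N$, with basis $e_i$ indexed by $i\in\mathbf Z/N$, and let $S$ be the shift $e_i\mapsto e_{i+1}$. Define an affine transformation of $\mathbf R^N$ by
$$\alpha(x)=Sx+\tfrac1n e_0 .$$
For $0\leq r\leq N$ we have
$$\alpha^r(x)=S^rx+\tfrac1n(e_0+\dots+e_{r-1}).\tag{4}$$
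In particular $\alpha^N$ is the translation by $\delta=\frac1n\sum_ie_i$.

Let $\Pi$ be the group generated by $\alpha$ and the translations by $M$. Then $M$ is normal in $\Pi$, and $\Pi/M$ is cyclic of order $nN$, generated by $\alpha$. The translations in $\Pi$ form the lattice $\Lambda=M+\mathbf Z\delta$. Let
$$c:\Pi\longrightarrow\Pi/\Lambda=\mathbf Z/N$$
be the quotient map, with $c(\alpha)=1$. In this section all coefficient groups carry the trivial action.

PROPOSITION 4. *The map $c^*:H^3(\mathbf Z/N,\mathbf Q/\mathbf Z)\to H^3(\Pi,\mathbf Q/\mathbf Z)$ is zero.*

*Proof.* For any $r\geq1$, the group $H^3(\mathbf Z/r,\mathbf Q/\mathbf Z)=H^4(\mathbf Z/r,\mathbf Z)$ is cyclic of order $r$. It is generated by $u_r^2$, where $u_r\in H^2(\mathbf Z/r,\mathbf Z)$ corresponds to the character $1\mapsto1/r$. Restriction to any subgroup is surjective.

Put $G=\Pi/M=\mathbf Z/nN$. Inflation takes $u_N$ to $nu_{nN}$, so it maps $H^3(\mathbf Z/N,\mathbf Q/\mathbf Z)$ into $n^2H^3(G,\mathbf Q/\mathbf Z)$. Let $C\subset G$ be the subgroup of index $n^2$, which has order $\varepsilon n$. Restriction followed by corestriction is multiplication by $n^2$, so every inflated class is a corestriction from $C$. Corestriction commutes with inflation. It is therefore enough to prove that
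$$H^3(C,\mathbf Q/\mathbf Z)\longrightarrow H^3(\Pi',\mathbf Q/\mathbf Z)\tag{5}$$
is zero, where $\Pi'=\langle M,\alpha^{n^2}\rangle$ is the preimage of $C$.

Project $\mathbf R^N$ onto the $\varepsilon$ coordinates whose indices are multiples of $n^2$. The action of $\Pi'$ descends to $\mathbf R^\varepsilon$. Its image $\Gamma$ is generated by $\mathbf Z^\varepsilon$ and the transformation $\rho$ induced by $\alpha^{n^2}$. By (4),
$$\rho(x)=x+\tfrac1n\quad\text{if $n$ is odd},\qquad\qquad\rho(x,y)=\big(y+\tfrac1n,\;x\big)\quad\text{if $n$ is even}.$$
In both cases $\rho$ has order $\varepsilon n$ modulo $\mathbf Z^\varepsilon$. So $\Pi'\to C$ factors through $\Gamma$.

We claim that $\Gamma$ acts freely. For odd $n$ it consists of translations. For even $n$, an element that is not a translation is $\rho^r$ with $r$ odd, followed by an integral translation. It changes $x+y$ by an element of $r/n+\mathbf Z$. This is nonzero because $n$ is even, which proves the claim.

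Thus $\Gamma$ is the fundamental group of the aspherical manifold $\mathbf R^\varepsilon/\Gamma$, a circle or a Klein bottle. Hence $H^3(\Gamma,\mathbf Q/\mathbf Z)=0$, and (5) vanishes. □

Let $\iota\in H^1(\mathbf Z/N,\mathbf Z/N)$ be the identity character. Let $\partial$ be the Bockstein map of $0\to\mathbf Z/N\to\mathbf Z/N^2\to\mathbf Z/N\to0$, and put
$$\omega=\iota\cup\partial\iota\in H^3(\mathbf Z/N,\mathbf Z/N).$$
If $N\mid m$, let $\omega_m\in H^3(\mathbf Z/N,\mathbf Z/m)$ be the image of $\omega$ under the embedding of coefficients $1\mapsto m/N$.

COROLLARY 5. *There is a multiple $m$ of $N^2$ such that $\omega_m$ inflates to zero in $H^3(\Pi/mM,\mathbf Z/m)$.*

*Proof.* The group $\Pi$ has a finitely generated free abelian subgroup of finite index. So its cohomology commutes with direct limits of coefficients. By Proposition 4, $c^*\omega_{m'}=0$ for some $m'$.

For the same reason, the cohomology of $\Pi$ with finite coefficients agrees with that of its profinite completion [Se, I, §2.6]. The subgroups $m''M$ are cofinal among those of finite index. Hence $\omega_{m'}$ dies in $\Pi/m''M$ for some $m''$. Take for $m$ a common multiple of $m'$, $m''$ and $N^2$. □

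We fix such an $m$ from now on, and write $\overline\Pi=\Pi/mM$.

## 5. The invariant of an unramified character

Let $k$ be a number field containing a primitive $m$-th root of unity $\zeta$. It is totally imaginary, so there is a canonical isomorphism $H^3(\mathcal O_k,\mathbf G_m)\cong\mathbf Q/\mathbf Z$ [Ma]. The homomorphism $\mathbf Z/m\to\mathbf G_m$ sending $1$ to $\zeta$ gives a map
$$\operatorname{inv}:H^3(\mathcal O_k,\mathbf Z/m)\longrightarrow\mathbf Q/\mathbf Z .$$
For an everywhere unramified character $\chi:G_k\to\mathbf Z/N$, define
$$\operatorname{cs}(\chi)=\operatorname{inv}(\chi^*\omega_m).$$
We use two known descriptions of this number. Signs will play no role.

*The Artin symbol formula* [B+]. Suppose that $\chi$ is the Kummer character of $a\in k^*$, with $\mu_N$ identified with $\mathbf Z/N$ by $\zeta^{m/N}$. Write $a\mathcal O_k=\mathfrak a^N$, and view $\chi$ as a character of the class group. Then
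$$\operatorname{cs}(\chi)=\pm\chi(\mathfrak a)/N .\tag{6}$$
To recall the reason: the image of $\chi$ in $H^1(\mathcal O_k,\mu_N)$ maps to $\mathfrak a^{\pm1}$ in $\operatorname{Pic}(\mathcal O_k)$. Since $k$ contains $\mu_{N^2}$, the sequence defining $\partial$ maps to the Kummer sequence. So $\partial\chi$ maps to the Chern class of $\mathfrak a^{\pm1}$ in $H^2(\mathcal O_k,\mu_N)$. Pairing $\chi$ with a Chern class gives the Artin symbol.

*The decomposition formula* [C+]. Let $w$ be a cocycle representing $\omega_m$. Since $H^3(G_k,\mathbf Z/m)=0$, there is a $2$-cochain $e$ on $G_k$ with $de=\chi^*w$. For each finite place $v$ there is an *unramified* $2$-cochain $b_v$ on $G_{k_v}$, meaning one inflated from the unramified quotient, with $db_v=\chi^*w$. It exists, and is unique up to a coboundary, because $\widehat{\mathbf Z}$ has cohomological dimension $1$. Let $\gamma_v\in\operatorname{Br}(k_v)$ be the class of $b_v-e$, with $\mathbf Z/m$ identified with $\mu_m$ by $\zeta$. Then $\gamma_v=0$ for almost all $v$, and
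$$\sum_v\operatorname{inv}_v\gamma_v=\pm\operatorname{cs}(\chi).\tag{7}$$

LEMMA 6. *Let $k_0$ be a number field containing $\zeta$. There are a finite extension $k/k_0$, an everywhere unramified character $\chi:G_k\to\mathbf Z/N$, and a prime $\mathfrak p$ of $k$ such that*

1. *$\mathfrak p^N$ is principal and $\chi(\mathfrak p)$ generates $\mathbf Z/N$;*
2. *$\operatorname{cs}(\chi)$ has order $N$.*

*Proof.* Choose a modulus $\mathfrak f$ of $k_0$, supported on the primes dividing $N$, such that every element congruent to $1$ modulo $\mathfrak f$ is an $N$-th power in the completions at those primes. Every ray class contains infinitely many prime ideals. So we can choose a prime element $\varpi_1\equiv1\pmod{\mathfrak f}$ of $\mathcal O_{k_0}$ not dividing $N$. We can then choose a second prime element $\varpi_2\equiv1\pmod{\mathfrak f}$ that is a primitive root modulo $\varpi_1$. Put
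$$k=k_0\big((\varpi_1\varpi_2)^{1/N}\big),\qquad L=k\big(\varpi_1^{1/N}\big)=k\big(\varpi_2^{1/N}\big).$$

The extension $k/k_0$ has degree $N$ and is totally ramified at $\varpi_1$. Thus $\varpi_1\mathcal O_k=\mathfrak p^N$ for a prime $\mathfrak p$ with the same residue field as $\varpi_1$. The first description of $L$ shows that $L/k$ is unramified away from $\mathfrak p$. The second shows that it is unramified at $\mathfrak p$, with residue degree $N$.

Let $\chi$ be the Kummer character of $\varpi_1$. Then 1 holds, and 2 follows from (6). □

## 6. Torsors of large index

### 6.1. *The construction*

LEMMA 7. *Let $K$ be a number field. There are a number field $k_0\supseteq K(\zeta)$, an elliptic curve $\mathcal E$ over $\mathcal O_{k_0}$, and a section $P\in\mathcal E(\mathcal O_{k_0})$ that has order exactly $nm$ in every fibre.*

*Proof.* Choose an imaginary quadratic field $D$ in which every prime dividing $nm$ splits. Let $E$ be an elliptic curve with complex multiplication by $\mathcal O_D$. Take $k_0\supseteq K(\zeta)D$ so large that $E$ is defined over $k_0$, has good reduction everywhere, and has rational $nm$-torsion. Let $P$ generate $E[nm]$ as an $\mathcal O_D$-module.

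Suppose $\ell^a$ exactly divides $nm$, with $\ell$ prime. At a place not above $\ell$, reduction is injective on $E[\ell^a]$. At a place above $\ell$ the reduction is ordinary, and the kernel of reduction on $E[\ell^a]$ is $E[\mathfrak l^a]$ for one of the two primes $\mathfrak l$ of $D$ above $\ell$. The quotient is isomorphic to $\mathcal O_D/\overline{\mathfrak l}^{\,a}=\mathbf Z/\ell^a$, and the $\ell$-part of $P$ generates it. So the $\ell$-part of $P$ has order $\ell^a$ in every fibre. □

Apply Lemma 6 to this $k_0$, obtaining $k$, $\chi$ and $\mathfrak p$. Let $L/k$ be the extension cut out by $\chi$, and identify its Galois group with $\mathbf Z/N$. We now work over $\mathcal O_k$.

The homomorphism
$$\tfrac1nM\longrightarrow\mathcal E^N(\mathcal O_k),\qquad(x_i)\longmapsto(nx_i\cdot P),$$
commutes with the shift $S$ and has kernel $mM$ in every fibre. It therefore gives an action of $\overline\Pi$ on $\mathcal E^N$, in which $\Lambda/mM$ acts freely by translations. Let $\overline\Pi$ act on $\operatorname{Spec}\mathcal O_L$ through $c$. The diagonal action on the product is free, and we define
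$$\mathcal X=\big(\mathcal E^N\times_{\mathcal O_k}\operatorname{Spec}\mathcal O_L\big)/\,\overline\Pi .$$
This scheme is smooth and projective over $\mathcal O_k$. Let $X$ be its generic fibre. The covering that defines $\mathcal X$ gives a homomorphism
$$\psi:\pi_1(\mathcal X)\longrightarrow\overline\Pi\qquad\text{such that $c\circ\psi$ is the pullback of }\chi .\tag{8}$$

PROPOSITION 8. *The variety $X$ is a locally trivial torsor of period $n$ under an abelian variety over $k$, and $X(L)\neq\emptyset$.*

*Proof.* Let $A_0$ be the abelian variety $E^N/(\Lambda/mM)$. The generator of $\mathbf Z/N=\Pi/\Lambda$ acts on it by $x\mapsto Sx+\tau$, where $\tau$ is the image of $\frac1ne_0$. Since $e_0\in\Lambda$, we have $n\tau=0$.

The variety $X$ is the twist of $A_0$ by $L/k$ under this action. Hence it is a torsor under the abelian variety $A$ obtained by twisting $A_0$ with $S$ alone. It splits over $L$, and it is represented by a cocycle with values in $A[n]$. So its period divides $n$. Each closed fibre of $\mathcal X$ is likewise a torsor under an abelian variety, and has a rational point by Lang's theorem. Hensel's lemma gives $X(k_v)\neq\emptyset$ for finite $v$, and the infinite places are complex.

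It remains to bound the period from below. The coordinates of an element of $\Lambda$ have integral sum, since $n\mid N$. So summation $\mathcal E^N\to\mathcal E$ induces a morphism from $\mathcal X$ to
$$\mathcal X'=\big(\mathcal E\times_{\mathcal O_k}\operatorname{Spec}\mathcal O_{L'}\big)/(\mathbf Z/nm).$$
Here $L'/k$ is cut out by $\chi\bmod n$, and $1\in\mathbf Z/nm$ acts on $\mathcal E$ by translation by $P$ and on $\operatorname{Spec}\mathcal O_{L'}$ by $1\in\mathbf Z/n$. The generic fibre $X'$ is a torsor under $E/\langle nP\rangle$, and its class is the image of that of $X$. It is locally trivial, so by Cassels' theorem [Ca1] its period equals its index. It suffices to show that $n$ divides this index.

Suppose $X'$ has a point over a finite extension $F/k$. The point extends to $\mathcal O_F$. Pulling back the covering of $\mathcal X'$ gives an everywhere unramified character $\chi':G_F\to\mathbf Z/nm$ congruent to $\chi$ modulo $n$. Since $\mathfrak p^N$ is principal, $\chi'(\mathfrak p\mathcal O_F)$ is killed by $N$. As $N\mid m$, this value is divisible by $n$. Modulo $n$ it equals
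$$\chi\big(N_{F/k}(\mathfrak p\mathcal O_F)\big)=[F:k]\,\chi(\mathfrak p).$$
But $\chi(\mathfrak p)$ generates $\mathbf Z/N$, so $n$ divides $[F:k]$. □

### 6.2. *The index*

THEOREM 9. *The torsor $X$ satisfies*
$$\operatorname{ind}(X)=\operatorname{ind}_{\mathrm{BM}}(X)=N(n).$$

*Proof.* Since $X(L)\neq\emptyset$, the index divides $N$. By (1), it suffices to show that $N$ divides the degree of every unobstructed family.

Take $w$, $e$, $b_v$ and $\gamma_v$ as in the decomposition formula. By Corollary 5, there is a $2$-cochain $b$ on $\overline\Pi$, with values in $\mathbf Z/m$, such that $db=c^*w$. By (8), the cochains $\psi^*b$ and $e$ have the same coboundary on $\pi_1(X)$. So $\psi^*b-e$ is a cocycle. Identifying $\mathbf Z/m$ with $\mu_m$, we obtain a class $\beta\in\operatorname{Br}(X)$.

Let $v$ be a finite place, and let $x$ be a closed point of $X_{k_v}$ with residue field $F$. Since $\mathcal X$ is proper, $x$ extends to the ring of integers of $F$. Hence the homomorphism $G_F\to\overline\Pi$ obtained from $x$ and $\psi$ is unramified. The pullback of $b$ to $G_F$ is then an unramified cochain with coboundary $\chi^*w$. So is the restriction of $b_v$, and the two differ by a coboundary. Therefore $\beta(x)$ is the image of $\gamma_v$ in $\operatorname{Br}(F)$, and its invariant is $[F:k_v]\operatorname{inv}_v\gamma_v$.

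It follows that $\langle\beta,z_v\rangle=\deg(z_v)\operatorname{inv}_v\gamma_v$ for every local $0$-cycle $z_v$. The complex places contribute nothing. So for a family $(z_v)$ of degree $d$, formula (7) gives
$$\sum_v\langle\beta,z_v\rangle=\pm\,d\cdot\operatorname{cs}(\chi).$$
By Lemma 6, this vanishes only if $N\mid d$. □

COROLLARY 10. *Over every number field $K$ there are an abelian variety and an element of its Shafarevich-Tate group whose period is $n$ and whose index is divisible by $N(n)$.*

*Proof.* Take the Weil restriction $Y$ of $X$ from $k$ to $K$. By Shapiro's lemma, $Y$ is locally trivial of period $n$. If $Y$ has a point over $F/K$, then $X$ has a point over each factor of $F\otimes_Kk$. The degrees of these factors over $k$ are divisible by $N$, and their sum is $[F:K]$. □

*Remarks.* 1. For $n=2$, Theorem 9 gives an abelian variety of dimension $8$ with an element of $\text{Ш}$ of order $2$ and index $8$.

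2. The examples can be made principally polarized. By Zarhin's trick, $(A\times A^\vee)^4$ has a principal polarization. The torsor $X\times A^3\times(A^\vee)^4$ under it has the same period and index as $X$.

## 7. Consequences of the conjecture on $0$-cycles

Let $X$ be a smooth projective geometrically integral variety over a number field. The conjecture of Colliot-Thélène, Sansuc, Kato and Saito, called (E) in [Wi, §1.1], asserts the exactness of
$$\widehat{\mathrm{CH}_0}(X)\longrightarrow\prod_v\widehat{\mathrm{CH}_0}(X_{k_v})\longrightarrow\operatorname{Hom}(\operatorname{Br}(X),\mathbf Q/\mathbf Z).$$
Here the hat denotes the inverse limit of the quotients by positive integers, and at an archimedean place one first divides by the norms from $\mathbf C$. See also [CT]. The degree of an element of $\widehat{\mathrm{CH}_0}(X)$ lies in $\operatorname{ind}(X)\widehat{\mathbf Z}$. Comparing degrees at a finite place shows that (E) implies $\operatorname{ind}(X)=\operatorname{ind}_{\mathrm{BM}}(X)$.

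THEOREM 11. *Let $K$ be a number field, and assume* (E) *for torsors under abelian varieties over $K$.*

1. *The index of every locally trivial torsor of period $n$ over $K$ divides $N(n)$, and some such torsor has index $N(n)$.*
2. *Suppose that $n$ is a power of a prime $p$. For any abelian variety $A$ over $K$, there is a single finite extension $F/K$ that kills all of $\text{Ш}(A)[n]$ and whose degree has $p$-part at most $N(n)$.*

*Proof.* Part 1 follows from Corollaries 3 and 10. For part 2, the group $\text{Ш}(A)[n]$ is finite. The product of the corresponding torsors is a locally trivial torsor of period dividing $n$ under a power of $A$. By Corollary 3 and (E), its index divides $N(n)$. So it has a closed point whose degree has $p$-part at most $N(n)$. □

*Question.* Can the bound in Theorem 11 be deduced from the finiteness of Shafarevich-Tate groups alone? Without (E), we do not know any bound for the index on $\text{Ш}(A)[n]$ that is independent of $\dim A$.
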